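\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rn}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pin}{\mathrm{pin}}
\newcommand{\mc}{\mathrm{mc}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\title{Beyond the Model: Agnostic Low-Rank Density Estimation\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank constraint frees the histogram from the curse of dimensionality, and the target density need not satisfy the constraint: up to a small additive term, a minimum-distance estimator is within a factor $3$ of the best multi-view histogram in $L^1$. That estimator takes exponential time. We show that a guarantee of this kind, with a better factor, can be had in quasi-polynomial time. For an arbitrary density on $[0,1)^d$, our estimator has $L^1$ error at most $(2+\gamma)\OPT+\eps$, where $\OPT$ is the error of the best mixture of $k$ separable histograms with $b$ bins per axis. It uses $(db)^{O(\gamma^{-2}\log^4(k/\eps))}$ samples and time, and assumes nothing about separation, weights or identifiability. To our knowledge, a constant factor in such time is new even for a single product distribution on the Boolean cube. The result extends to mixtures with Lipschitz or log-concave marginals, including axis-aligned Gaussian mixtures. A factor below $2$ requires exponentially many samples. For the factor $2+\gamma$ we prove a statistical query lower bound of $d^{\Omega(\gamma^{-1}\log(2+\gamma k))}$.
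\end{abstract}

\section{Introduction}\label{sec:intro}
A nonparametric density estimator is expected to work when its model is wrong. Nobody who draws a histogram believes that the target is piecewise constant. The histogram is useful because its error is comparable to that of the best piecewise constant approximation, whatever the target is. In $d$ dimensions, with $b$ bins per axis, this guarantee costs about $b^d$ samples.

Vandermeulen and Ledent \cite{VL21} showed that a guarantee of the same type is available from far fewer samples if one competes only with the class $\sH_{d,b}^k$ of histograms of nonnegative rank at most $k$. Their Proposition 2.1 gives an estimator $V_n$ such that, for every density $p$, with high probability
\begin{equation}\label{eqn:VL}
\|V_n-p\|_1\le 3\min_{q\in\sH_{d,b}^k}\|p-q\|_1+\widetilde O\big(\sqrt{bdk/n}\big).
\end{equation}
They single out this oracle inequality as the message of their work, since it makes rank a tuning parameter, like bin width, and not an assumption. They also point out that their estimator is computationally intractable. It searches a cover whose size is exponential in $bdk$. So the exponential dependence on dimension has moved from the sample size to the running time.

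In this paper we show that it can be removed from both at once. We give an estimator that satisfies an oracle inequality with any prescribed constant larger than $2$, at a cost that is polynomial in $d$ and $b$ with an exponent polylogarithmic in the rank and the inverse accuracy.

\subsection{Density Models}
A \emph{multi-view model} with $k$ components is a density
\begin{equation}\label{eqn:model}
q(x_1,\ldots,x_d)=\sum_{i=1}^k w_i\,q_{i,1}(x_1)\cdots q_{i,d}(x_d),
\end{equation}
where $w$ is a probability vector and the marginals $q_{i,j}$ are one-dimensional densities. Let $\sH_{d,b}$ be the set of densities on $[0,1)^d$ that are constant on each of the $b^d$ cubes of the regular grid. The class $\sH_{d,b}^k$ of \emph{multi-view histograms} consists of the models \eqref{eqn:model} with all $q_{i,j}\in\sH_{1,b}$. In terms of bin probabilities, these are exactly the mixtures of $k$ product distributions on $[b]^d$. We will also consider Lipschitz and log-concave marginals.

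These models serve only as benchmarks. The data $X_1,\ldots,X_n$ are drawn independently from an arbitrary density $p$, and we write
\[
\OPT=\min_{q\in\sH_{d,b}^k}\|p-q\|_1 .
\]
This is known as the \emph{agnostic} setting. The estimator is not told the value of $\OPT$.

\subsection{Overview of Results}
Our main result, Theorem \ref{thm:main}, is an estimator with error at most $(2+\gamma)\OPT+\eps$ whose sample size and running time are
\[
(db)^{O(\gamma^{-2}\log^4(k/\eps))}.
\]
Taking $\gamma=1$ recovers the constant in \eqref{eqn:VL}. Corollary \ref{cor:nonpar} gives the same oracle inequality for multi-view models with Lipschitz marginals, and for those with log-concave marginals on $\rn^d$.

We then ask how much could be improved. Proposition \ref{prop:two} shows that a constant below $2$ needs $\Omega(2^{d/2})$ samples, already when $k=1$ and $b=2$. Theorem \ref{thm:sq} shows that the approach to $2$ has a computational price: for statistical query algorithms, the exponent of $d$ must be $\Omega(\gamma^{-1}\log(2+\gamma k))$. In that model, an exponent polynomial in $1/\gamma$ and $\log k$ is therefore unavoidable.

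\subsection{Previous Work}
The bound \eqref{eqn:VL} rests on the minimum-distance method \cite{Yat85,DL01}. Chan et al.\ \cite{CDSS14} showed that a constant below $2$ is impossible in general. Bousquet, Kane and Moran \cite{BKM19} attained $2$ for finite classes by allowing the estimate to leave the class. These selection methods examine every candidate, so they take exponential time on a cover of $\sH_{d,b}^k$.

Most computable low-rank estimators are analyzed for a target that lies in the model. Spectral methods recover components under linear independence conditions \cite{SADX14}. Near-optimal $L^1$ rates are known for $d=2$ \cite{JO20,CKT25}, and for higher-order tensors under incoherence and signal strength conditions \cite{TCKTZ26}. Without such conditions, Feldman, O'Donnell and Servedio \cite{FOS08} learn mixtures of product distributions in time $(d/\eps)^{O(k^3)}$ for constant $b$, and Chen and Moitra \cite{CM19} reduce the exponent to $O(k^2)$ for $b=2$. None of these results is an oracle inequality with an absolute constant.

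The closest results come from robust statistics. Diakonikolas et al.\ \cite{DKKLMS16} obtained error $\widetilde O(\sqrt{\OPT})$ for one binary product distribution, and a smaller power of $\OPT$ for a mixture of two balanced ones. For one binary product, Arulandu et al.\ \cite{ADKL25} improved the error to $O(\OPT\log(1/\OPT))$ in polynomial time. They also proved that a constant factor has superpolynomial statistical query complexity. For a single Gaussian with identity covariance, a constant factor was obtained in \cite{DKS17}, in time whose exponent grows as $\eps\to0$. For Gaussian mixtures with fixed $k$, error a small power of $\OPT$ is known in general \cite{BDJKKV22}, and error $\widetilde O(\OPT)$ under regularity conditions \cite{LM22}. These last two works allow general covariances, which we do not.

Several of our ingredients have precedents. Finding a rough cover of the components and then fitting locally is the plan of Diakonikolas and Kane \cite{DK20} for spherical Gaussian mixtures. Also for correctly specified spherical Gaussian mixtures, Do and Dao \cite{DD26} use anchors, assign each observation to an anchor using a noisy copy of it, and fit a tapered series. Our estimator has the same outline. Maintaining a cover while adding one coordinate at a time appears in product state tomography \cite{BBK25}. Removing outliers until low-degree polynomials have controlled means is the method of \cite{DKS18,KSV24,KSTV25,KSTV26} in supervised learning, and our filter is a variant of the linear program in \cite{KSV24}. The step that gives the sharp constant, Proposition \ref{prop:cert}, is new as far as we know. Classical tools are credited where they are used.

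\section{Theoretical Results}\label{sec:theory}
This section states the upper and lower bounds. Section \ref{sec:estimator} describes the estimator, and the appendix contains the proofs.

\subsection{Notation}\label{ssec:notation}
Let $[b]=\{1,\ldots,b\}$, and assume $d,b\ge2$. For a signed measure $\mu$ and a function $f$ on $[b]^d$ we write $\mu(f)=\sum_x\mu(x)f(x)$ and $\|\mu\|_1=\sum_x|\mu(x)|$. Products such as $f\mu$, minima, square roots and positive parts $\mu_+$ are taken pointwise. Constants in $O(\cdot)$ and $\poly(\cdot)$ are absolute.

The \emph{affinity} of two distributions is $\aff(P,Q)=\sum_x\sqrt{P(x)Q(x)}$. It is multiplicative for product distributions and does not decrease under marginalization. For product distributions with marginals $Q_j$ and $U_j$ we use the metric $\dist$ given by
\begin{equation}\label{eqn:dist}
\dist(Q,U)^2=\sum_{j}\big\|\sqrt{Q_j}-\sqrt{U_j}\big\|_2^2=2\sum_j\big(1-\aff(Q_j,U_j)\big)\le2\ln\frac1{\aff(Q,U)}.
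\end{equation}

An \emph{anchor} is a product distribution $U$ whose marginal probabilities are all at least $1/(db)$. Given an anchor, fix for each $j$ an orthonormal basis of $L^2(U_j)$, indexed by $0,\ldots,b-1$, whose element of index $0$ is the constant $1$. The products $\chi_a$, $a\in\{0,\ldots,b-1\}^d$, form an orthonormal basis of $L^2(U)$. We write $\hat f(a)=U(f\chi_a)$, and $|a|$ for the number of nonzero entries of $a$. Let
\[
\Pi_Df=\sum_{|a|\le D}\hat f(a)\chi_a .
\]
A function has \emph{degree} at most $D$ if $f=\Pi_Df$. Equivalently, it is a sum of functions of at most $D$ coordinates each. There are at most $(db)^D$ indices with $|a|\le D$, and $\|\chi_a\|_\infty\le(db)^{|a|/2}$.

Running time counts real arithmetic operations, evaluations of elementary functions and random draws. All convex programs are solved only to inverse polynomial accuracy, for which the ellipsoid method suffices \cite{GLS88}.

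\subsection{Estimator Theoretical Results}
\paragraph{Main Technical Tools}
The $L^1$ distance is a supremum over bounded test functions. An outlier can move the mean of a bounded function only by its own mass, which is why minimum-distance estimators are robust. Efficient algorithms use low-degree polynomials as tests instead. These are unbounded, and the usual analysis loses at least a logarithmic factor.

We connect the two kinds of test through bounded functions that can be computed, in expectation, after a few random coordinates have been erased. All powers of such a function $F$ are close to low-degree polynomials, and hence so is $\sqrt{1+\eta\pm F}$ for $\eta>0$. This gives an approximate sum-of-squares proof that the truncation $\Pi_DF$ is bounded by $1+\eta$. A linear program then reweights the sample so that this proof also applies to the outliers that remain. To make use of this, we first split the data into parts, on each of which the best multi-view model is close to a known product distribution times a low-degree polynomial. The split preserves $L^1$ distances exactly.

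\subsubsection{Finite-Sample Oracle Inequalities}
\begin{thm}\label{thm:main}
Let $k\ge1$, $0<\gamma\le1$ and $0<\eps\le1/2$. There is a randomized estimator $V_n\in\sH_{d,b}$, with sample size $n$ and running time at most $(db)^{O(\gamma^{-2}\log^4(k/\eps))}$, that has the following property. For every density $p$ on $[0,1)^d$ and every $q\in\sH_{d,b}^k$, with probability at least $1-\eps$,
\begin{equation}\label{eqn:robust}
\|V_n-q\|_1\le(1+\gamma)\|p-q\|_1+\eps .
\end{equation}
In particular, with probability at least $1-\eps$,
\begin{equation}\label{eqn:oracle}
\|V_n-p\|_1\le(2+\gamma)\min_{q\in\sH_{d,b}^k}\|p-q\|_1+\eps .
\end{equation}
\end{thm}

The estimate is returned as an explicit formula, up to a normalizing constant. Within the same time bound one can evaluate the formula and, in expected time, draw an exact sample from $V_n$. The constant can be estimated to relative error $\zeta$ at an extra cost of a factor $\zeta^{-2}$.

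The exponent does not depend on $b$, so we can afford a fine grid and compete with classes that involve no bins.

\begin{cor}\label{cor:nonpar}
Let $k,\gamma,\eps$ be as in Theorem \ref{thm:main}. In each of the following cases there is an estimator $V_n$ such that, for every density $p$, with probability at least $1-\eps$,
\[
\|V_n-p\|_1\le(2+\gamma)\inf_{q\in\mathcal Q}\|p-q\|_1+\eps .
\]
\begin{enumerate}[label=(\alph*)]
\item $\mathcal Q$ is the class of models \eqref{eqn:model} on $[0,1)^d$ with $L$-Lipschitz marginals, $L\ge1$. The sample size and running time are $(dL/\eps)^{O(\gamma^{-2}\log^4(k/\eps))}$.
\item $\mathcal Q$ is the class of models \eqref{eqn:model} on $\rn^d$ with log-concave marginals. The sample size and running time are $(dk/\eps)^{O(\gamma^{-2}\log^4(k/\eps))}$.
\end{enumerate}
\end{cor}

Part (b) includes all mixtures of $k$ Gaussians with diagonal covariances, with no bounds on the means or variances.

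\subsubsection{Lower Bounds}
The constant $2$ cannot be lowered for this model. The idea is that of \cite{CDSS14,BKM19}, and we include a short proof for product distributions.

\begin{prop}\label{prop:two}
Let $k=1$, $b=2$ and $0\le c<2$. There is an $\eps>0$ such that, for all large $d$, no estimator using $n\le2^{d/2}/4$ samples satisfies $\|V_n-p\|_1\le c\,\OPT+\eps$ with probability at least $2/3$ for every $p\in\sH_{d,2}$.
\end{prop}

A \emph{statistical query} algorithm \cite{Kea98,FGRVX17} with tolerance $\zeta$ does not see samples. It adaptively chooses functions $\varphi$ with $|\varphi|\le1$, and receives for each an arbitrary number within $\zeta$ of $\int\varphi p$.

\begin{thm}\label{thm:sq}
Let $s\ge3$ be odd, $r\ge1$ and $b=2$. Let $k\ge1$ if $r=1$, and $k\ge s2^r$ if $r>1$. Suppose that a statistical query algorithm makes $m$ queries of tolerance $\zeta$ and, for every $p\in\sH_{d,2}$, returns with probability at least $2/3$ a density $V$ with
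\[
\|V-p\|_1\le\Big(2+\frac1{2s}\Big)\OPT+\frac1{100s^4}.
\]
Then $m/\zeta^2\ge\frac1{100}\binom{d}{rs}$ for all $d\ge d_0(r,s)$.
\end{thm}

For $\gamma\le1/6$, let $s$ be the largest odd number below or equal to $1/(2\gamma)$, and take $r$ as large as $k$ permits. This gives the exponent $\Omega(\gamma^{-1}\log(2+\gamma k))$ once $\eps$ is a small multiple of $\gamma^4$.

\subsection{Discussion}
Inequality \eqref{eqn:robust} can be read as a statement about contamination. If a multi-view histogram $q$ is changed into $p$ by adding and removing mass in any way, the estimator recovers $q$ with error barely larger than the size of the change. The factor does not depend on $k$, even when the change is large enough to erase some components and invent others.

Theorem \ref{thm:main} is weaker than \eqref{eqn:VL} in two respects. First, $V_n$ need not have rank $k$. Second, its sample size is quasi-polynomial and not nearly linear in $bdk$, so Corollary \ref{cor:nonpar}(a) does not reproduce the rate $\widetilde O(n^{-1/3})$ of \cite{VL21}. Theorem \ref{thm:sq} and the lower bound of \cite{ADKL25} are evidence that the total cost cannot be made polynomial in all parameters. They apply only to statistical query algorithms, and they leave a polynomial gap in the exponent.

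The Tucker model of \cite{VL21} is covered when its core tensor has nonnegative rank at most $k$, since it is then a multi-view model with $k$ components. Some restriction on the core is needed, because a $2\times\cdots\times2$ core already describes every distribution on $\{0,1\}^d$.

\section{The Estimator}\label{sec:estimator}
We replace each observation by its bin, so the data come from a distribution $P$ on $[b]^d$. The following parameters are fixed from here through Appendix \ref{appx:finite}. We have not tried to optimize their constants.
\begin{gather*}
\alpha=\frac{\eps}{60k},\qquad \beta=\frac{\alpha^2}{16},\qquad M=\Big\lceil\frac{64}{\alpha^4}\ln\frac4\alpha\Big\rceil,\qquad \kappa=\frac\alpha M,\qquad R=1024\ln\frac M{\alpha\beta},\\
t=3\Big\lceil104R+8\ln\frac6\kappa\Big\rceil,\qquad \eta=\frac\gamma3,\qquad \tau=\frac{\eta}{5t^2},\qquad \lambda=\frac{\kappa e^{-t}}4,\qquad \delta=\frac{\kappa\lambda}{10},\\
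D=t+\Big\lceil\frac2{\eta\tau}\ln^2\frac{8\cdot3^t}{\delta}\Big\rceil,\qquad N=(db)^{2D}.
\end{gather*}
Note that $t=O(\log(k/\eps))$ and $D=O(\gamma^{-2}\log^4(k/\eps))$.

For an anchor $U$, a set $J\subseteq[d]$ with $|J|\le t$ and a point $y\in[b]^J$, the \emph{pinned anchor} $W_{J,y}$ is $U$ conditioned on $x_J=y$. There are at most $N$ of these, and $U$ is one of them. They account for the few coordinates at which a component near $U$ takes a value that is very rare under $U$. Let $\sP$ be the space of functions of degree at most $2D$. For a function $f$ and a signed measure $A$ define
\[
\|f\|_\pin=\max_{J,y}W_{J,y}(|f|),\qquad \|A\|_\pin^*=\max\{A(f):f\in\sP,\ \|f\|_\pin\le1\}.
\]
Define $\|\cdot\|_\mc$ and $\|\cdot\|_\mc^*$ in the same way, with each $W_{J,y}$ replaced by the empirical measure of $\poly(N)$ simulated draws from it.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
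\item \emph{Anchors.} From a first batch of data, compute anchors $U^1,\ldots,U^M$ by the procedure of Proposition \ref{prop:anchors}.

\item \emph{Labels.} Take a second batch, of size $n=\poly(N)$. For each observation $x$ draw a fresh uniformly random set $S\subseteq[d]$. Say that $\ell$ \emph{beats} $\ell'$ if
\[
\sum_{j\in S}\frac{U^\ell_j(x_j)-U^{\ell'}_j(x_j)}{U^\ell_j(x_j)+U^{\ell'}_j(x_j)}>0.
\]
Label $x$ with the smallest $\ell$ that beats every $\ell'$ with $\dist(U^\ell,U^{\ell'})^2>R/4$, or with $1$ if there is none. Let $P_n^\ell$ put mass $1/n$ on each observation with label $\ell$.

\item \emph{Filter.} For each $\ell$, using the norms of $U^\ell$, find $A^\ell$ that maximizes
\[
\|A\|_1-\lambda\|A\|_\mc^*\qquad\text{over measures }0\le A\le P_n^\ell,
\]
up to additive error $\kappa$.

\item \emph{Series.} With the basis of $U^\ell$ and the multipliers $\omega_j$ of Lemma \ref{lem:mult}, set
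\[
\widehat P^\ell=\Big(\|P_n^\ell\|_1-\|A^\ell\|_1+\sum_{|a|\le D}\omega_{|a|}\,A^\ell(\chi_a)\,\chi_a\Big)U^\ell .
\]

\item \emph{Output.} Let $\widehat P=\sum_\ell\widehat P^\ell$. Return the histogram $V_n$ with bin probabilities $\widehat P_+/\|\widehat P_+\|_1$.
\end{enumerate}

\section{Conclusion}
Rank can serve as a tuning parameter for arbitrary densities without an exponential cost in either samples or time, and with an oracle constant as close to the optimal value $2$ as desired. Our estimator is far from practical, and we report no experiments. It remains open to determine the exact exponent, and to decide whether a constant factor is possible at similar cost with an estimate that itself has small nonnegative rank.

\appendix
\section*{Appendix Overview}
Appendix \ref{appx:basic} develops the approximation theory of erasable functions. Appendix \ref{appx:local} analyzes Steps 1 and 2. Appendix \ref{appx:finite} analyzes the remaining steps and proves Theorem \ref{thm:main} and Corollary \ref{cor:nonpar}. Appendix \ref{appx:lower} proves the lower bounds and is independent of the others.

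\section{Theoretical Basics}\label{appx:basic}
\subsection{Notation}
Fix an anchor $U$. For $z>0$ let $\|v\|_{(z)}^2=\sum_az^{|a|}\hat v(a)^2$. This norm increases with $z$, and its dual with respect to the inner product of $L^2(U)$ is $\|\cdot\|_{(1/z)}$.

For $0<\pi<1$, call a function $F$ on $[b]^d$ \emph{$\pi$-erasable} if $F=\E_I f_I$, where the random set $I\subseteq[d]$ contains each coordinate independently with probability $\pi$, $|f_I|\le1$, and $f_I$ does not depend on the coordinates in $I$. The definition does not refer to any anchor. If some coordinates of a $\pi$-erasable function are fixed, the result is a $\pi$-erasable function of the others, as one sees by averaging over the part of $I$ that lies in the fixed coordinates.

\subsection{Preliminary Results}
All of our sampling errors are controlled by one standard fact.

\begin{lem}\label{lem:sample}
Let $(f_\theta)$ be functions indexed by a subset of the Euclidean ball of radius $K$ in $\rn^K$, $K\ge2$, with $\|f_\theta\|_\infty\le K$ and $\|f_\theta-f_{\theta'}\|_\infty\le K\|\theta-\theta'\|_2$. Let $0<\zeta<1$. With $\poly(K/\zeta)$ independent samples from any distribution, with probability at least $1-\zeta$ every $f_\theta$ has empirical mean within $\zeta$ of its expectation.
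\end{lem}
\begin{proof}
The index set has a $\zeta/(4K)$-net of size at most $(12K^2/\zeta)^K$. Apply Hoeffding's inequality with accuracy $\zeta/2$ to each point of the net and take a union bound.
\end{proof}

\begin{lem}\label{lem:powers}
If $F$ is $\pi$-erasable, then for all integers $m\ge1$ and $r\ge0$,
\[
\|F^m-\Pi_rF^m\|_{L^2(U)}\le e^{-\pi r/(4m)}.
\]
\end{lem}
\begin{proof}
For $y>0$ let $Y_I$ be the self-adjoint operator that multiplies $\chi_a$ by $y^{|\{j\in I:\,a_j\ne0\}|/2}$. It acts only on the coordinates in $I$, so it commutes with multiplication by $f_I$. Hence $\langle u,f_Iv\rangle=\langle Y_I^{-1}u,f_IY_Iv\rangle$ in $L^2(U)$. Also $\E_I\|Y_Iv\|_{L^2(U)}^2=\|v\|_{(1-\pi+\pi y)}^2$. Averaging over $I$ and using Cauchy--Schwarz gives
\[
|\langle u,Fv\rangle|\le\|u\|_{(1-\pi+\pi/y)}\,\|v\|_{(1-\pi+\pi y)}\qquad\text{for all }u,v.
\]
Taking $v=1$ and $y\to\infty$ shows that $\|F\|_{(1+\pi)}\le\|F\|_{(1/(1-\pi))}\le1$. Next take $v=F^m$ and $y=1+1/m$. The two subscripts become $1-\pi/(m+1)$ and $1+\pi/m$, so
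\[
\|F^{m+1}\|_{(1+\pi/(m+1))}\le\|F^m\|_{(1+\pi/m)}.
\]
By induction $\|F^m\|_{(1+\pi/m)}\le1$ for all $m$. The tail is therefore at most $(1+\pi/m)^{-r/2}\le e^{-\pi r/(4m)}$.
\end{proof}

The truncation taken with respect to $U$ remains accurate under every pinned anchor.

\begin{lem}\label{lem:pinned}
If $F$ is $\tau$-erasable and $W$ is a pinned anchor of $U$, then for all $m\ge1$,
\[
\|F^m-\Pi_DF^m\|_{L^2(W)}\le3^te^{-\tau(D-t)/(4m)}.
\]
\end{lem}
\begin{proof}
Let $W=W_{J,y}$ and $H=F^m$, and let $E_j$ average coordinate $j$ under $U_j$. Write $H=\sum_{I\subseteq J}H_I$, where
\[
H_I=\prod_{j\in I}(1-E_j)\prod_{j\in J\setminus I}E_j\,H
\]
collects the terms $\hat H(a)\chi_a$ with $\{j\in J:a_j\neq0\}=I$. After setting $x_J=y$, the function $H_I-\Pi_DH_I$ becomes the part of $H_I(y,\cdot)$ of degree larger than $D-|I|$. Now $H_I(y,\cdot)$ is a signed sum of $2^{|I|}$ averages of restrictions $H(y',\cdot)$, and each restriction is the $m$th power of a $\tau$-erasable function. By Lemma \ref{lem:powers}, the contribution of $I$ has norm at most $2^{|I|}e^{-\tau(D-t)/(4m)}$. Finally $\sum_{I\subseteq J}2^{|I|}\le3^t$.
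\end{proof}

The polynomial $\Pi_DF$ may be very large at some points. The next result says that a nonnegative measure with moderate dual norm nevertheless treats it as a bounded function.

\begin{prop}\label{prop:cert}
Let $F$ be $\tau$-erasable. Then $\|F-\Pi_DF\|_\pin\le\delta$, and every nonnegative measure $A$ satisfies
\[
|A(\Pi_DF)|\le(1+\eta)\|A\|_1+2\delta\|A\|_\pin^* .
\]
\end{prop}
\begin{proof}
Put $\Lambda=\ln(8\cdot3^t/\delta)\ge2$, so that $\eta\tau(D-t)\ge2\Lambda^2$. The first claim is Lemma \ref{lem:pinned} with $m=1$, because $\tau(D-t)/4\ge\Lambda$.

Recall that $\sqrt{1-u}=1-\sum_{m\ge1}c_mu^m$ on $[-1,1]$, with $c_m\ge0$ and $\sum_mc_m=1$. Thus
\[
H:=\sqrt{1+\eta-F}=\sqrt{1+\eta}\,\Big(1-\sum_{m\ge1}c_m(1+\eta)^{-m}F^m\Big).
\]
Let $h=\Pi_DH$. For each pinned anchor $W$, Lemma \ref{lem:pinned} and the inequality of arithmetic and geometric means give
\[
\|H-h\|_{L^2(W)}\le\sqrt2\,3^t\sup_{m\ge1}\exp\Big(-\frac{\eta m}2-\frac{\tau(D-t)}{4m}\Big)\le\sqrt2\,3^te^{-\Lambda}\le\frac\delta4 .
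\]
Since $|H|\le\sqrt3$, Cauchy--Schwarz yields $W(|H^2-h^2|)\le\frac\delta4(2\sqrt3+\frac\delta4)\le\delta$. Hence the function
\[
f=1+\eta-\Pi_DF-h^2=(F-\Pi_DF)+(H^2-h^2)
\]
satisfies $\|f\|_\pin\le2\delta$. The first expression shows that $f\in\sP$. As $A(h^2)\ge0$, we get
\[
A(\Pi_DF)\le(1+\eta)\|A\|_1-A(f)\le(1+\eta)\|A\|_1+2\delta\|A\|_\pin^* .
\]
The same argument applies to $-F$.
\end{proof}

Lastly we turn an arbitrary bounded test into an erasable one without changing its low-degree part. Chebyshev extrapolation of the noise operator is a classical device; see for example \cite{EI20}.

\begin{lem}\label{lem:mult}
There are explicit numbers $\omega_0,\omega_1,\ldots\in[-2,2]$, with $\omega_j=1$ for $j\le t$, such that for every $\varphi$ with $|\varphi|\le1$,
\[
\sum_a\omega_{|a|}\hat\varphi(a)\chi_a=(1+\eta)F\qquad\text{for some $\tau$-erasable }F.
\]
\end{lem}
\begin{proof}
Let $\rho=1-\tau$ and $u_i=(1+\cos(i\pi/t))/2$ for $0\le i\le t$. Let $c_i$ be the value at $1/\rho$ of the $i$th Lagrange basis polynomial for these nodes, and define
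\[
\omega_j=\sum_{i=0}^tc_i(\rho u_i)^j,
\]
with $0^0=1$. Interpolation is exact in degree at most $t$, so $\omega_j=1$ for $j\le t$. The sign of $c_i$ is $(-1)^i=\mathsf T_t(2u_i-1)$, where $\mathsf T_t$ is the Chebyshev polynomial. Since $2/\rho-1\le1+\eta/(2t^2)\le\cosh(\sqrt\eta/t)$,
\[
\sum_i|c_i|=\mathsf T_t(2/\rho-1)\le\cosh\sqrt\eta\le1+\eta .
\]
Let $T_u$ multiply $\chi_a$ by $u^{|a|}$. For $u\in[0,1]$ this operator averages over resampling each coordinate from $U_j$ with probability $1-u$, so it does not increase the supremum norm. Thus $\varphi'=(1+\eta)^{-1}\sum_ic_iT_{u_i}\varphi$ is bounded by $1$. The required function is $F=T_\rho\varphi'$. It is $\tau$-erasable, with $f_I$ the average of $\varphi'$ over the coordinates in $I$.
\end{proof}

\section{Localization Results}\label{appx:local}
\subsection{Anchors}
\begin{prop}\label{prop:anchors}
There is a procedure that uses $(db)^{O(\log(1/\alpha))}$ time and samples from $P$ and returns $M$ anchors with the following property. For each product distribution $Q$ with $\aff(P,Q)\ge\alpha$, with probability at least $1-\alpha$ some returned anchor $U$ has $\aff(Q,U)\ge\beta$.
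\end{prop}
\begin{proof}
The procedure has rounds $j=1,\ldots,d$, each with fresh samples. Round $j$ receives a list of anchors on the first $j-1$ coordinates, initially the empty product, and appends a uniform marginal to each. Within the round, $P$ and $Q$ denote the marginals on the first $j$ coordinates. Their affinity is still at least $\alpha$. We assume that some received anchor has affinity at least $\beta$ with $Q$ on the first $j-1$ coordinates, and show that this is likely to persist.

\emph{Fitting a distribution.} Let $t_0=\lceil\log_2(64e\alpha^{-4}\beta^{-2})\rceil$. For each extended anchor $U$ let $\phi_U(x)$ be the vector $(\sqrt{U(x)}\chi_a(x))_{|a|\le t_0}$. Let $\Phi(x)$ be the block-diagonal matrix with blocks $\phi_U(x)\phi_U(x)^T$, and let $N_0$ be its order. Orthonormality gives $\sum_x\Phi(x)=\mathrm{Id}$. So for every symmetric matrix $\Sigma$ in
\[
\sS=\{\Sigma\succeq \mathrm{Id}/(2N_0):\tr\Sigma=1\},
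\]
the function $\nu_\Sigma(x)=\tr(\Sigma\Phi(x))$ is a strictly positive probability distribution. Put $\Gamma(\Sigma)=\E_{X\sim P}[\Phi(X)/\nu_\Sigma(X)]$.

If $\Sigma$ maximizes $P(\ln\nu_\Sigma)$ over $\sS$, then $\tr(\Gamma(\Sigma)\Sigma')\le\tr(\Gamma(\Sigma)\Sigma)=1$ for all $\Sigma'\in\sS$. This is the usual first-order condition for a mixture likelihood \cite{Lin83}. Choosing $\Sigma'=\mathrm{Id}/(2N_0)+uu^T/2$ for unit vectors $u$ shows that $\|\Gamma(\Sigma)\|_{\mathrm{op}}\le2$.

The functions $u^T\Phi u/\nu_\Sigma$ are bounded by $2N_0$, are $O(N_0^2)$-Lipschitz in $(u,\Sigma)$, and are convex in $\Sigma$. By Lemma \ref{lem:sample}, with $\poly(N_0d/\alpha)$ samples and probability at least $1-\alpha/(2d)$, the empirical version $\widehat\Gamma$ is within $1/2$ of $\Gamma$ in operator norm throughout $\sS$. We minimize the convex function $\|\widehat\Gamma(\Sigma)\|_{\mathrm{op}}$ to accuracy $1/2$. The resulting $\nu=\nu_\Sigma$ satisfies
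\begin{equation}\label{eqn:gamma}
\E_{X\sim P}[\Phi(X)/\nu(X)]\preceq4\,\mathrm{Id}.
\end{equation}

\emph{The fit overlaps $Q$.} Let $U$ be the extension of the good anchor. Expand $\sqrt Q$ in the orthonormal basis $(\sqrt U\chi_a)$ of $\ell^2([b]^j)$. The squared coefficients form a product distribution on the indices $a$, under which $a_i\ne0$ with probability $1-\aff(Q_i,U_i)^2$. These probabilities sum to at most $2\ln(1/\beta)+1$. Markov's inequality for $2^{|a|}$ bounds the weight of $\{|a|>t_0\}$ by $2^{-t_0}e\beta^{-2}\le\alpha^4/64$. So there is a function $v=u^T\phi_U$, with $\|u\|_2\le1$, such that $\||v|-\sqrt Q\|_2\le\alpha^2/8$. By H\"older's inequality and \eqref{eqn:gamma},
\[
\frac{7\alpha}8\le\sum_x\sqrt P\,|v|\le\Big(\sum_x\frac{Pv^2}\nu\Big)^{1/4}\Big(\sum_xP\Big)^{1/4}\Big(\sum_x|v|\sqrt\nu\Big)^{1/2}\le\Big(2\sum_x|v|\sqrt\nu\Big)^{1/2}.
\]
It follows that $\aff(\nu,Q)\ge\frac{49}{128}\alpha^2-\frac18\alpha^2\ge\alpha^2/4$.

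\emph{Extracting product distributions.} For $x\in[b]^j$, let $Z^x$ be the product distribution whose $i$th marginal is the conditional distribution $\nu(\cdot\mid x_1,\ldots,x_{i-1})$. Summing over $x_j,x_{j-1},\ldots,x_1$ in turn gives
\[
\sum_x\frac{\sqrt{\nu(x)Q(x)}}{\aff(Q,Z^x)}=\sum_x\prod_{i=1}^j\frac{\sqrt{Z^x_i(x_i)Q_i(x_i)}}{\aff(Q_i,Z_i^x)}=1 .
\]
This is the martingale identity behind the Hellinger process \cite{JS03}. Let $\mathcal E=\{x:\aff(Q,Z^x)\ge\alpha^2/8\}$. The identity shows that $\sum_{x\notin\mathcal E}\sqrt{\nu Q}\le\alpha^2/8$. Therefore
\[
\sqrt{\nu(\mathcal E)}\ge\sum_{x\in\mathcal E}\sqrt{\nu Q}\ge\alpha^2/8 .
\]

To form the new list, draw independent points $x\sim\nu$ and, for each, take the anchor with marginals $(1-1/d)Z_i^x+1/(db)$. For $x\in\mathcal E$ its affinity with $Q$ is at least $(1-1/d)^{d/2}\alpha^2/8\ge\beta$. We draw $\lceil64\alpha^{-4}\ln(4d/\alpha)\rceil$ points in the rounds $j<d$, and $M$ points in the last round. The probability that some round fails is at most $\alpha/2+\alpha/4+\alpha/4$.

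Each entry of $\Phi$ is a product of functions of one coordinate. So the marginals and conditionals of $\nu$ can be computed exactly in time $\poly(N_0db)$, and $\nu$ can be sampled one coordinate at a time. Since $N_0=(db)^{O(\log(1/\alpha))}$, the cost is as stated.
\end{proof}

\subsection{Labels}
Fix the anchors, and let $\psi_\ell(x)$ be the probability that Step 2 gives $x$ the label $\ell$. Then $\psi_\ell\ge0$ and $\sum_\ell\psi_\ell=1$. Each $\psi_\ell$ is $\frac12$-erasable, because the label depends only on $S$ and $x_S$.

\begin{lem}\label{lem:labels}
If a product distribution $Q$ has affinity at least $\beta$ with one of the anchors, then
\[
\sum_{\ell:\ \dist(Q,U^\ell)^2>R}Q(\psi_\ell)\le\alpha .
\]
\end{lem}
\begin{proof}
The argument follows the robust tests of Le Cam and Birg\'e \cite{Bir06}. Let $U$ be the anchor in the hypothesis, and let $U'$ be one of the anchors with $\dist(U,U')^2>R/4$. Put
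\[
f_j=\frac{U_j-U_j'}{U_j+U_j'},\qquad \Delta_j=(U_j+U'_j)(f_j^2),\qquad e_j=\big\|\sqrt{Q_j}-\sqrt{U_j}\big\|_2 .
\]
Then $|f_j|\le1$, $U_j(f_j)=\Delta_j/2$, $U_j(f_j^2)\le\Delta_j$ and $\sum_j\Delta_j\ge\dist(U,U')^2$. From $Q_j=U_j+2\sqrt{U_j}(\sqrt{Q_j}-\sqrt{U_j})+(\sqrt{Q_j}-\sqrt{U_j})^2$ we obtain
\[
Q_j(f_j)\ge\frac{\Delta_j}2-2e_j\sqrt{\Delta_j}-e_j^2\ge\frac{\Delta_j}4-5e_j^2,\qquad Q_j(f_j^2)\le2\Delta_j+2e_j^2 .
\]
As $e^{-u}\le1-u+u^2$ for $|u|\le1$, this gives $Q_j(e^{-f_j/16})\le1-\Delta_j/128+e_j^2$. Each $j$ lies in $S$ with probability $1/2$. So for $x\sim Q$, by Markov's inequality and \eqref{eqn:dist}, the probability that $U$ fails to beat $U'$ is at most
\[
\exp\Big(\frac12\sum_je_j^2-\frac1{256}\sum_j\Delta_j\Big)\le\beta^{-1}e^{-R/1024}=\frac\alpha M .
\]
With probability at least $1-\alpha$, then, $U$ beats every such $U'$. In that case $U$ is eligible as a label and no such $U'$ is. The chosen anchor is thus within $\sqrt R/2$ of $U$. By \eqref{eqn:dist}, $U$ is within $\sqrt R/2$ of $Q$.
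\end{proof}

\subsection{Local Structure}
Call a nonnegative measure $G$ \emph{regular} at an anchor $U$ if
\begin{enumerate}[label=(\roman*),nosep]
\item $\|G-hU\|_1\le\kappa$ for some $h$ of degree at most $t$, and
\item $\|(G-e^tW)_+\|_1\le\kappa$ for some mixture $W$ of the pinned anchors of $U$.
\end{enumerate}
The regular measures form a convex set that contains $0$.

\begin{lem}\label{lem:regular}
If $Q$ is a product distribution with $\dist(Q,U)^2\le R$, and $\psi\ge0$ is $\frac12$-erasable, then $\psi Q$ is regular at $U$.
\end{lem}
\begin{proof}
Let $r=t/3$ and $e_j=\|\sqrt{Q_j}-\sqrt{U_j}\|_2$. Write $Q_j=g_jU_j+Q_j^\bullet$, where $Q_j^\bullet$ is the restriction of $Q_j$ to the set $\{Q_j>4U_j\}$. On this set both $Q_j/4$ and $U_j$ are at most $(\sqrt{Q_j}-\sqrt{U_j})^2$. Off it, $(Q_j-U_j)^2/U_j\le9(\sqrt{Q_j}-\sqrt{U_j})^2$. Hence
\[
\theta_j:=\|Q_j^\bullet\|_1\le4e_j^2,\qquad U_j(g_j)=1-\theta_j,\qquad \operatorname{Var}_{U_j}(g_j)\le U_j\big((g_j-1)^2\big)\le9e_j^2 .
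\]
Expand the product $Q$ according to the set $J$ of coordinates that use $Q_j^\bullet$. The terms with $|J|>r$ have total mass at most $2^{-r}\prod_j(1+\theta_j)\le2^{-r}e^{4R}$. The other terms sum to
\[
Q'=\sum_{|J|\le r}\ \sum_{y\in[b]^J}c_{J,y}\,g^J\,W_{J,y},\qquad c_{J,y}=\prod_{j\in J}Q_j^\bullet(y_j),\quad g^J=\prod_{j\notin J}g_j .
\]
The sum $c$ of the coefficients $c_{J,y}$ lies in $[1,e^{4R}]$, and $\|g^J\|_{(2)}^2\le\prod_j(1+18e_j^2)\le e^{18R}$.

For (i), fix $J$ and $y$, write $\psi^y=\psi(y,\cdot)$, and work on the coordinates outside $J$. In $L^2$ we have $\|g^J\|\le e^{9R}$ and $\|g^J-\Pi_rg^J\|\le2^{-r/2}e^{9R}$. Lemma \ref{lem:powers} gives $\|\psi^y-\Pi_r\psi^y\|\le e^{-r/8}$. By Cauchy--Schwarz,
\[
W_{J,y}\big(|g^J\psi^y-\Pi_rg^J\cdot\Pi_r\psi^y|\big)\le2e^{9R-r/8}.
\]
The ratio $W_{J,y}/U$ depends only on $x_J$. So $h=\sum_{J,y}c_{J,y}\,(W_{J,y}/U)\,\Pi_rg^J\cdot\Pi_r\psi^y$ has degree at most $3r=t$, and
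\[
\|\psi Q-hU\|_1\le2^{-r}e^{4R}+2e^{13R-r/8}\le\kappa .
\]

For (ii), let $W=c^{-1}\sum_{J,y}c_{J,y}W_{J,y}$ and $K=e^t/c$. Since $\psi\le1$ and $(g-K)_+\le g^2/K$,
\[
\|(\psi Q-e^tW)_+\|_1\le2^{-r}e^{4R}+\sum_{J,y}c_{J,y}W_{J,y}\big((g^J-K)_+\big)\le2^{-r}e^{4R}+e^{26R-t}\le\kappa .\qedhere
\]
\end{proof}

\section{Finite Sample Theoretical Results}\label{appx:finite}
\subsection{The Bound for One Label}
Condition on the anchors. In the second batch, an observation equals $x$ and has label $\ell$ with probability $P^\ell(x)=\psi_\ell(x)P(x)$.

\begin{prop}\label{prop:local}
Let $G$ be a fixed measure that is regular at $U^\ell$. With probability at least $1-\kappa$,
\[
\|\widehat P^\ell-G\|_1\le(1+\eta)^2\|P^\ell-G\|_1+45\kappa .
\]
\end{prop}
\begin{proof}
We drop the superscript $\ell$. Let $h$ and $W$ be as in the definition of regularity, and let $C=\min(P,G,e^tW)$. Then $C(|f|)\le e^t\|f\|_\pin$ for every function $f$, and
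\begin{equation}\label{eqn:common}
\|P-C\|_1+\|G-C\|_1\le\|P-G\|_1+2\kappa .
\end{equation}
For the analysis only, mark an observation $x$ with this label as \emph{clean} with probability $C(x)/P(x)$. Let $C_n\le P_n$ put mass $1/n$ on each clean observation, so that $\E C_n=C$.

\emph{Sampling error.} For $f\in\sP$ there are at most $N$ coefficients, each at most $\sqrt N\,U(|f|)$ in absolute value, and the corresponding basis functions are bounded by $\sqrt N$. So $\|f\|_\infty\le N^2\|f\|_\pin$. Apply Lemma \ref{lem:sample} to $f$ and $|f|$, as $f$ ranges over the unit ball of $(\sP,\|\cdot\|_\pin)$. We do this for each pinned anchor and, after multiplying by the indicator of being clean, for the data. Since $1/\kappa\le N$, samples of size $\poly(N)$ ensure the following with probability at least $1-\kappa$. First, $\|P_n\|_1\le\|P\|_1+\kappa$. Second, for all $f\in\sP$,
\begin{equation}\label{eqn:good}
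\tfrac12\|f\|_\pin\le\|f\|_\mc\le2\|f\|_\pin,\qquad|C_n(f)-C(f)|\le\kappa\|f\|_\pin,\qquad C_n(|f|)\le2e^t\|f\|_\pin .
\end{equation}
We work on this event. The two dual norms then agree within a factor $2$, and every measure $0\le C'\le C_n$ has $\|C'\|_\pin^*\le2e^t$.

\emph{The filter.} Write $A=C_n-A^-+A^+$, where $A^-=(C_n-A)_+$ is the clean mass that was removed and $A^+=(A-C_n)_+$ is the other mass that was kept. The measure $A+A^-=\max(A,C_n)$ is feasible in Step 3. Comparing its objective value with that of $A$ gives
\[
\|A^-\|_1\le\kappa+\lambda\|A^-\|_\mc^*\le\kappa+4\lambda e^t=2\kappa .
\]
Comparing with the zero measure gives $\|A\|_\mc^*\le2/\lambda$. Hence
\[
\|A^+\|_\pin^*\le\|A\|_\pin^*+\|C_n-A^-\|_\pin^*\le\frac4\lambda+2e^t\le\frac5\lambda .
\]
Taking $f=1$ in \eqref{eqn:good}, we also have
\begin{equation}\label{eqn:mass}
\|P_n\|_1-\|A\|_1+\|A^+\|_1=\|P_n\|_1-\|C_n\|_1+\|A^-\|_1\le\|P-C\|_1+4\kappa .
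\end{equation}

\emph{The series.} Let $|\varphi|\le1$, and let $F$ be given by Lemma \ref{lem:mult}. By the definition of Step 4,
\[
\widehat P(\varphi)=\big(\|P_n\|_1-\|A\|_1\big)U(\varphi)+(1+\eta)A(\Pi_DF).
\]
The function $(1+\eta)F-\varphi$ is bounded by $3$ and is orthogonal to $h$ in $L^2(U)$. So $|G(\varphi)-(1+\eta)G(F)|\le3\kappa$. Now decompose
\[
A(\Pi_DF)-G(F)=A^+(\Pi_DF)-A^-(\Pi_DF)+(C_n-C)(\Pi_DF)+C(\Pi_DF-F)-(G-C)(F).
\]
By Proposition \ref{prop:cert}, the bounds above and $\delta=\kappa\lambda/10$, the five terms are bounded in absolute value by
\[
(1+\eta)\|A^+\|_1+\kappa,\qquad5\kappa,\qquad2\kappa,\qquad\kappa,\qquad\|G-C\|_1,
\]
respectively. Combining these with \eqref{eqn:mass} and then \eqref{eqn:common},
\begin{align*}
|\widehat P(\varphi)-G(\varphi)|&\le(1+\eta)^2\big(\|P_n\|_1-\|A\|_1+\|A^+\|_1+\|G-C\|_1\big)+21\kappa\\
&\le(1+\eta)^2\big(\|P-G\|_1+6\kappa\big)+21\kappa .
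\end{align*}
Take the supremum over $\varphi$.
\end{proof}

\subsection{Multi-view Histograms}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ and $G=\sum_{i=1}^kw_iQ^i$ be the bin probabilities of $p$ and $q$, where the $Q^i$ are product distributions. Then $\|P-G\|_1\le\|p-q\|_1$.

\emph{Discarding components.} Call $i$ \emph{visible} if $\aff(P,Q^i)\ge\alpha$. Write $G=G'+G''$, where $G'$ is the sum over visible components. Since $\min(P,Q^i)\le\sqrt{PQ^i}$, we have $\|\min(P,G'')\|_1\le k\alpha$. The identity $|u-v|=u+v-2\min(u,v)$ and the inequality $\min(P,G)\le\min(P,G')+\min(P,G'')$ give
\begin{equation}\label{eqn:discard}
\|P-G'\|_1+\|G''\|_1\le\|P-G\|_1+2\|\min(P,G'')\|_1\le\|P-G\|_1+2k\alpha .
\end{equation}

\emph{Summing over labels.} By Proposition \ref{prop:anchors}, with probability at least $1-k\alpha$ every visible component has affinity at least $\beta$ with some anchor. Condition on such anchors, and set
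\[
G^\ell=\sum_{i\text{ visible},\ \dist(Q^i,U^\ell)^2\le R}w_i\,\psi_\ell Q^i .
\]
By Lemma \ref{lem:regular}, $G^\ell$ is regular at $U^\ell$. By Lemma \ref{lem:labels}, $\sum_\ell\|\psi_\ell G'-G^\ell\|_1\le\alpha$. Because the $\psi_\ell$ are a partition of unity, $\sum_\ell\|P^\ell-\psi_\ell G'\|_1=\|P-G'\|_1$. Proposition \ref{prop:local} holds for all labels with probability at least $1-M\kappa=1-\alpha$, and then
\begin{align*}
\|\widehat P-G\|_1&\le\sum_\ell\|\widehat P^\ell-G^\ell\|_1+\alpha+\|G''\|_1\\
&\le(1+\eta)^2\big(\|P-G'\|_1+\alpha\big)+46\alpha+\|G''\|_1\\
&\le(1+\eta)^2\|P-G\|_1+58k\alpha .
\end{align*}
We have $(1+\eta)^2\le1+\gamma$ and $58k\alpha\le\eps$. The failure probability is at most $(k+1)\alpha\le\eps$.

\emph{Normalizing.} As $\omega_0=1$, the signed measure $\widehat P$ has total mass $\sum_\ell\|P_n^\ell\|_1=1$. Let $m$ be the mass of its negative part. Replacing $\widehat P$ by $\widehat P_+$ lowers the distance to $G$ by exactly $m$. Dividing by $\|\widehat P_+\|_1=1+m$ raises it by at most $m$. This proves \eqref{eqn:robust}. Applying it to a minimizing $q$ and using the triangle inequality proves \eqref{eqn:oracle}.

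\emph{Cost.} Steps 1, 2 and 4 take time $\poly(N)$. On the event \eqref{eqn:good}, the unit ball of $\|\cdot\|_\mc$ in the coefficient space of $\sP$ is an explicitly given convex body that lies between the Euclidean balls of radii $1/N$ and $2N^2$. So Step 3 maximizes a concave, $\poly(N)$-Lipschitz function over a box of dimension at most $n$, and this function can be evaluated by linear optimization over that body. This takes time $\poly(N)$. If any step exceeds its time bound, we return the uniform density.

Finally $|\widehat P^\ell|\le3NU^\ell$. Rejection sampling from $M^{-1}\sum_\ell U^\ell$ therefore produces exact draws from the output, with acceptance probability $\|\widehat P_+\|_1/(3MN)\ge1/(3MN)$. The acceptance frequency estimates the normalizing constant.
\end{proof}

\subsection{Lipschitz and Log-Concave Marginals}
\begin{proof}[Proof of Corollary \ref{cor:nonpar}]
We use the fact that the $L^1$ distance between two product densities is at most the sum of the distances between their marginals.

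(a) Averaging an $L$-Lipschitz density over $b$ equal bins changes it by at most $L/b$ in $L^1$. With $b=\lceil6dL/\eps\rceil$, every member of $\mathcal Q$ is thus within $\eps/6$ of $\sH_{d,b}^k$. Apply Theorem \ref{thm:main} with accuracy $\eps/2$.

(b) We choose the bins from a preliminary sample. Fix $q=\sum_iw_iq_i\in\mathcal Q$ whose distance to $p$ is within $\alpha$ of the infimum. Let $\mu_{ij}$ and $\sigma_{ij}$ be the mean and standard deviation of its marginal $q_{i,j}$. This marginal is unimodal and bounded by $1/\sigma_{ij}$ \cite[Lemma 5.5]{LV07}. Let $K=\lceil8d/\alpha^2\rceil$. Call a pair of points $(X,Y)$ \emph{good for $i$} if, for every $j$,
\[
|X_j-\mu_{ij}|\le K\sigma_{ij},\qquad|Y_j-\mu_{ij}|\le K\sigma_{ij},\qquad|X_j-Y_j|\ge\sigma_{ij}/K .
\]
Under $q_i\otimes q_i$ this fails with probability at most $d(2/K^2+2/K)\le\alpha^2/2$. Now call $i$ visible if $\int\min(p,q_i)\ge\alpha$. In that case $p\otimes p$ and $q_i\otimes q_i$ have a common part of mass at least $\alpha^2$, so a pair from $p\otimes p$ is good for $i$ with probability at least $\alpha^2/2$. Draw $\lceil2\alpha^{-2}\ln(1/\alpha)\rceil$ pairs. With probability at least $1-k\alpha$, each visible $i$ has a good pair.

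For every pair drawn, cut axis $j$ at the points $X_j+m|X_j-Y_j|/K^2$, for integers $|m|\le2K^4$. Add arbitrary cuts so that all axes have the same number $b=\poly(dk/\eps)$ of cells. Give each bounded cell the uniform density and each unbounded cell any fixed density. This identifies distributions on $[b]^d$ isometrically with densities on $\rn^d$. Let $\bar q$ and $\bar q_i$ be the densities of this form that have the same cell probabilities as $q$ and $q_i$.

The grid of a good pair covers $[\mu_{ij}-K\sigma_{ij},\mu_{ij}+K\sigma_{ij}]$ with mesh at most $2\sigma_{ij}/K$. The function $q_{i,j}$ has total variation at most $2/\sigma_{ij}$, and mass at most $K^{-2}$ outside that interval. Hence $\|\bar q_i-q_i\|_1\le d(4/K+2/K^2)\le\alpha$ for visible $i$. Writing $q=q'+q''$ for the visible and the remaining parts, and arguing as for \eqref{eqn:discard},
\[
\|\bar q-p\|_1\le\alpha+\|q'-p\|_1+\|q''\|_1\le\|p-q\|_1+(2k+1)\alpha .
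\]
Apply Theorem \ref{thm:main}, with accuracy $\eps/2$, to the cells of fresh observations. The cell probabilities of $p$ and $q$ differ by at most $\|p-q\|_1$, so $\|V_n-\bar q\|_1\le(1+\gamma)\|p-q\|_1+\eps/2$. Add the last two bounds. The additive terms total at most $\eps/2+(2k+4)\alpha\le\eps$, and the failure probability is at most $\eps/2+k\alpha\le\eps$.
\end{proof}

\section{Lower Bounds}\label{appx:lower}
Identify the bins of $\sH_{d,2}$ with $\{-1,1\}^d$, so that integrals are uniform averages over the cube. Averaging an estimate over each bin does not increase its distance to a histogram, so we may assume that all estimates are histograms. Here $o(1)$ refers to $d\to\infty$.

Both proofs perturb a density by sparse random spikes. Let $q\ge1/2$ be a density and let $\Delta$ be a function with $\|\Delta\|_\infty\le1/4$. Define
\[
p_0(x)=q(x)+\tfrac12\,\xi_x\sign\Delta(x),\qquad\xi_x\sim\mathrm{Bernoulli}(2|\Delta(x)|).
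\]
Then $p_0\ge0$, $\E p_0=q+\Delta$ and $\E|p_0-q|=|\Delta|$. For any number $v$, the triangle inequality on the event $\xi_x=1$ gives
\begin{equation}\label{eqn:spike}
\E|v-p_0(x)|\ge(1-4\|\Delta\|_\infty)\,|v-q(x)|+|\Delta(x)| .
\end{equation}
So an estimate that does not know the spikes pays for them in addition to its distance from $q$.

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $\theta=(2-c)/8$ and $\eps=\theta^2$. For a uniformly random sign $\sigma$, take $q_\sigma=1+\sigma\theta x_1$ and $\Delta=1-q_\sigma$. Let $\xi_x=\xi_{-x}$, independently over the antipodal pairs. Then $p_0(x)+p_0(-x)=2$. So $p=p_0$ is a density, and each observation falls in a uniformly random pair.

With probability at least $15/16$ no pair is visited twice. Condition on this. Because $\E_\xi p=1$, the sample is independent of $\sigma$ and of the variables $\xi_x$ on the unvisited pairs. Those pairs make up a $1-o(1)$ fraction of the cube, and $|q_1-q_{-1}|=2\theta$ everywhere. Given the estimate $V_n$, at least one sign $\sigma$ therefore makes the integral of $|V_n-q_\sigma|$ over the unvisited pairs at least $\theta-o(1)$. Apply \eqref{eqn:spike} on these pairs and use Chebyshev's inequality. With conditional probability at least $1/2-o(1)$,
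\[
\|V_n-p\|_1\ge(2-4\theta)\theta-o(1)\qquad\text{and}\qquad\OPT\le\|p-q_\sigma\|_1\le\theta+o(1).
\]
Then $\|V_n-p\|_1-c\,\OPT\ge4\theta^2-o(1)>\eps$. The failure probability, averaged over $p$, is at least $15/32-o(1)>1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sq}]
\emph{The targets.} Let $\theta=1/(32s^3)$. Choose a uniformly random sign $\sigma$ and a uniformly random set $S\subseteq[d]$ of size $rs$. Split $S$, in order, into $s$ blocks of size $r$, and let $y_i$ be the product of the coordinates in block $i$. Put
\[
g=\sum_{i=1}^sy_i,\qquad\chi=(-1)^{(s-1)/2}\prod_{j\in S}x_j,\qquad\mu=\|g\|_1\ge1 .
\]
If $r=1$, let $q_\sigma=\prod_i(1+\sigma\theta y_i)$, a product density. If $r>1$, let $q_\sigma=\frac1s\sum_i(1+\sigma\theta sy_i)$. Each summand is a density that depends on $r$ bits, so $q_\sigma$ is a mixture of $s2^r$ product densities. In both cases $q_\sigma\in\sH_{d,2}^k$ and
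\begin{equation}\label{eqn:linear}
|q_\sigma-1-\sigma\theta g|\le\theta^2s^2\le\frac{\theta\mu}{32s}.
\end{equation}

The average of $y_1\sign g$ over $y_1$ is the indicator of $y_2+\cdots+y_s=0$, and on that event $\chi=y_1$. Hence $\int\chi\sign g=\int y_1\sign g=\mu/s$. Since $|g|\ge1$, we have $|g-\chi|=|g|-\chi\sign g$, and so $\|g-\chi\|_1=\mu(1-1/s)$. Let $\Delta=1+\sigma\theta\chi-q_\sigma$. By \eqref{eqn:linear},
\[
\|\Delta\|_1\le\theta\mu\Big(1-\frac{31}{32s}\Big),\qquad4\|\Delta\|_\infty\le8\theta s\le\frac1{12s}.
\]
Take the $\xi_x$ independent and let $p=p_0/\int p_0$. Then $\E_\xi p_0=1+\sigma\theta\chi$. Given $S$ and $\sigma$, for every fixed $|\varphi|\le1$ the integral $\int\varphi p_0$ has variance at most $2^{-d}$. In particular $\E\|p-p_0\|_1^2\le2^{-d}$.

\emph{The queries.} This part is the standard argument for parities \cite{BFJKMR94}. Suppose that $m/\zeta^2<\frac1{100}\binom d{rs}$. Fix the internal randomness of the algorithm, and answer each query $\varphi$ by $\int\varphi$. This determines $m$ queries and an output $V$, none of which depends on $(S,\sigma,\xi)$. By Parseval's identity, each query has $|\int\varphi\chi|>\zeta/2$ for at most $4/\zeta^2$ sets $S$. By Chebyshev's inequality, the probability that some query has $|\int\varphi(p-\E_\xi p_0)|>\zeta/2$ is $O(m2^{-d}/\zeta^2)=o(1)$. So all answers are valid for $p$ with probability at least $0.96-o(1)$.

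\emph{The error.} For each $S$, by \eqref{eqn:linear}, at least one sign has
\[
\|V-q_\sigma\|_1\ge\tfrac12\|q_1-q_{-1}\|_1\ge\theta\mu\Big(1-\frac1{32s}\Big).
\]
Given $S$ and $\sigma$, both $\|V-p_0\|_1$ and $\|q_\sigma-p_0\|_1$ have variance at most $2^{-d}$. So by \eqref{eqn:spike}, with probability at least $1/2-o(1)$,
\[
\|V-p\|_1\ge\theta\mu\Big(1-\frac1{12s}-\frac1{32s}\Big)+\|\Delta\|_1-o(1)\qquad\text{and}\qquad\OPT\le\|\Delta\|_1+o(1).
\]
On this event,
\[
\|V-p\|_1-\Big(2+\frac1{2s}\Big)\OPT\ge\frac{\theta\mu}s\Big(\frac{31}{32}-\frac12-\frac1{12}-\frac1{32}\Big)-o(1)\ge\frac1{96s^4}-o(1).
\]
Consider the oracle that answers $\int\varphi$ whenever that answer is valid. Against it the algorithm fails with probability at least $0.46-o(1)>1/3$, averaged over $p$. This is a contradiction for large $d$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADKL25} A. Arulandu, I. Diakonikolas, D. Kane, and J. Li. Agnostic product mixed state tomography via robust statistics. arXiv:2510.08472, 2025.
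\bibitem{BBK25} A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang. Learning the closest product state. In \emph{STOC}, 2025.
\bibitem{BDJKKV22} A. Bakshi, I. Diakonikolas, H. Jia, D. Kane, P. Kothari, and S. Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. In \emph{STOC}, 2022.
\bibitem{Bir06} L. Birg\'e. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42, 2006.
\bibitem{BFJKMR94} A. Blum, M. Furst, J. Jackson, M. Kearns, Y. Mansour, and S. Rudich. Weakly learning DNF and characterizing statistical query learning using Fourier analysis. In \emph{STOC}, 1994.
\bibitem{BKM19} O. Bousquet, D. Kane, and S. Moran. The optimal approximation factor in density estimation. In \emph{COLT}, 2019.
\bibitem{CDSS14} S.-O. Chan, I. Diakonikolas, R. Servedio, and X. Sun. Near-optimal density estimation in near-linear time using variable-width histograms. In \emph{NeurIPS}, 2014.
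\bibitem{CM19} S. Chen and A. Moitra. Beyond the low-degree algorithm: mixtures of subcubes and their applications. In \emph{STOC}, 2019.
\bibitem{CKT25} J. Chhor, O. Klopp, and A. Tsybakov. Generalized multi-view model: adaptive density estimation under low-rank constraints. \emph{J. Mach. Learn. Res.}, 2025.
\bibitem{DL01} L. Devroye and G. Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.
\bibitem{DKKLMS16} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, and A. Stewart. Robust estimators in high dimensions without the computational intractability. In \emph{FOCS}, 2016.
\bibitem{DK20} I. Diakonikolas and D. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. In \emph{FOCS}, 2020.
\bibitem{DKS17} I. Diakonikolas, D. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017.
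\bibitem{DKS18} I. Diakonikolas, D. Kane, and A. Stewart. Learning geometric concepts with nasty noise. In \emph{STOC}, 2018.
\bibitem{DD26} T. N. Do and H. Q. Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890, 2026.
\bibitem{EI20} A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probab. Theory Related Fields}, 178, 2020.
\bibitem{FOS08} J. Feldman, R. O'Donnell, and R. Servedio. Learning mixtures of product distributions over discrete domains. \emph{SIAM J. Comput.}, 37, 2008.
\bibitem{FGRVX17} V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala, and Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM}, 64, 2017.
\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
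\bibitem{JS03} J. Jacod and A. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Springer, second edition, 2003.
\bibitem{JO20} A. Jain and A. Orlitsky. Linear-sample learning of low-rank distributions. In \emph{NeurIPS}, 2020.
\bibitem{Kea98} M. Kearns. Efficient noise-tolerant learning from statistical queries. \emph{J. ACM}, 45, 1998.
\bibitem{KSTV25} A. Klivans, K. Stavropoulos, K. Tian, and A. Vasilyan. The power of iterative filtering for supervised learning with (heavy) contamination. arXiv:2505.20177, 2025.
\bibitem{KSTV26} A. Klivans, K. Stavropoulos, S. Tikhonov, and A. Vasilyan. Efficient robust learning at the information-theoretic limit. arXiv:2609.17655, 2026.
\bibitem{KSV24} A. Klivans, K. Stavropoulos, and A. Vasilyan. Learning constant-depth circuits in malicious noise models. arXiv:2411.03570, 2024.
\bibitem{Lin83} B. Lindsay. The geometry of mixture likelihoods: a general theory. \emph{Ann. Statist.}, 11, 1983.
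\bibitem{LM22} A. Liu and A. Moitra. Learning GMMs with nearly optimal robustness guarantees. In \emph{COLT}, 2022.
\bibitem{LV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 30, 2007.
\bibitem{SADX14} L. Song, A. Anandkumar, B. Dai, and B. Xie. Nonparametric estimation of multi-view latent variable models. In \emph{ICML}, 2014.
\bibitem{TCKTZ26} R. Tang, J. Chhor, O. Klopp, A. Tsybakov, and A. Zhang. Optimal estimation of discrete multiview distributions under heteroskedastic multinomial sampling. arXiv:2605.24858, 2026.
\bibitem{VL21} R. Vandermeulen and A. Ledent. Beyond smoothness: incorporating low-rank analysis into nonparametric density estimation. In \emph{NeurIPS}, 2021.
\bibitem{Yat85} Y. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Ann. Statist.}, 13, 1985.
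\end{thebibliography}

\end{document}
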